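\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, enumitem, hyperref}
\usepackage[margin=1.4in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fP}{\mathfrak{P}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title[Short lists containing a primitive element]{Short lists containing a primitive element in finite fields of small characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a fixed prime $p$ and every $n$, we construct in deterministic polynomial time a list of $O(n^2/\log n)$ elements of $\F_{p^n}$, more than half of which are primitive. The search sets of Shparlinski and of Shoup have sizes about $n^{10}$ and $n^6$. The main step is the construction of $O(n)$ generators of the multiplicative group. We also show that every irreducible polynomial of large degree $n$ over $\F_p$ has a primitive root of degree at most $4\log_p n$, which improves the constant $6$ in Shoup's theorem. Both results are unconditional. For prime fields, under the generalized Riemann hypothesis, we lower the exponent in the size of Bach's search set from $4$ to $3$.
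\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and let $F=\F_p[x]/(f)$, where $f$ is an irreducible polynomial of degree $n\geq 2$. Put
\[
M:=p^n-1 \quad\text{and}\quad r:=\omega(M),
\]
where $\omega$ counts distinct prime factors. For fixed $p$ we have $r\ll n/\log n$. An element of the cyclic group $F^*$ is \emph{primitive} if it generates the group, or equivalently if it is not an $\ell$-th power for any prime $\ell\mid M$. Unless stated otherwise, polynomial time means $(pn)^{O(1)}$ bit operations.

It is a long-standing problem to find a primitive element in deterministic polynomial time. No efficient test for primitivity is known that avoids factoring $M$. One therefore separates out the \emph{search problem}: compute a list of elements, as short as possible, that is guaranteed to contain a primitive one. This is the problem studied here.

Lists of polynomial size were found independently by Shparlinski \cite{Shp90} and Shoup \cite{Sho92}. For fixed $p$, Shparlinski's list has $O(n^{10})$ elements. Shoup proved that there is a monic irreducible polynomial $g$ which is primitive modulo $f$ and satisfies
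\begin{equation}\label{shoup}
p^{\deg g}\ll_p r^4(\log r+1)^4n^2\ll_p n^6,
\end{equation}
so it suffices to list the polynomials of degree at most $6\log_p n+O(1)$. For prime fields, Bach \cite{Bach97} treated the small prime factors of $p-1$ separately. Under the generalized Riemann hypothesis (GRH) he obtained, in time $(\log p)^{O(1)}$, a list of size
\begin{equation}\label{bach}
O\big((\log p)^4(\log\log p)^{-3}\big).
\end{equation}
His method also applies to $F$, where it gives a list of roughly $n^4$ elements.

Later work went in other directions. Bhowmick and L\^e \cite{BL} studied the density of primitive elements among all polynomials of degree $C\log_p n$, and Shparlinski \cite{Shp18} obtained lists of size $p^{1/2+o(1)}n^{O(1)}$ for large $p$. Huang and Narayanan \cite{HN} gave an algorithm that looks for a single primitive element, but its success rests on unproved heuristics. Our first result lowers the exponent of $n$ to $2$, unconditionally and for every $n$.

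\begin{theorem}\label{theorem 1}
Let $q=p^a$ be the least power of $p$ with $q\geq (n+1)^2$. There is a deterministic polynomial-time algorithm that computes
\begin{enumerate}[label=(\roman*)]
\item at most $2\sqrt q+1$ elements which together generate $F^*$;
\item a list of $\lceil 4n\sqrt q/a\rceil$ elements of $F^*$ in which more than half of the entries are primitive.
\end{enumerate}
In particular, for fixed $p$ the generating set has size $O(n)$ and the list has size $O(n^2/\log n)$.
\end{theorem}

\begin{remark}
Since $(n+1)^2\leq q<p(n+1)^2$, the list has at most
\[
2\sqrt p\,\log p\,\frac{n(n+1)}{\log (n+1)}+1
\]
entries. If $p\geq (n+1)^2$ it has $\lceil 4n\sqrt p\rceil$ entries. For comparison with part (i), the generating sets that come directly from Weil's bound (see Chung \cite{Chung} and Wan \cite{Wan}) have about $n^2$ elements.
\end{remark}

A shorter list is available if nearly maximal order is enough.

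\begin{corollary}\label{corollary: order}
Fix $p$ and $0<\varepsilon<1$. In deterministic polynomial time one can compute $O(n)$ elements of $F^*$, one of which has order at least $M^{1-\varepsilon}$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lemma: combine} below to the $k=O(n)$ generators from Theorem~\ref{theorem 1}, with $B=\lceil k/\varepsilon\rceil$. This gives $B$ elements, and the indices of the subgroups that they generate have product at most $M^{k-1}$. The least of these indices is at most $M^\varepsilon$.
\end{proof}

The elements in Theorem~\ref{theorem 1} need not have small degree as polynomials in $x$. Our second result improves \eqref{shoup} itself.

\begin{theorem}\label{theorem 2}
Fix $p$ and $\varepsilon>0$, and let $n$ be large. For every irreducible $f\in\F_p[x]$ of degree $n$ there is a monic irreducible $g$ which is primitive modulo $f$ and satisfies
\[
p^{\deg g}\ll_{p,\varepsilon}\min\left\{r^2n^{2+\varepsilon},\ \frac{n^4}{(\log\log n)^2}\right\}.
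\]
In particular, $\deg g\leq 4\log_p n$ once $n$ is large enough in terms of $p$.
\end{theorem}

The passage from (i) to (ii) in Theorem~\ref{theorem 1} works in any finite field. In prime fields it improves \eqref{bach}.

\begin{corollary}\label{corollary: prime fields}
Assume GRH, and let $p$ be a large prime. In deterministic time $(\log p)^{O(1)}$ one can compute a list of $O\big((\log p)^3(\log\log p)^{-2}\big)$ residues modulo $p$ in which more than half of the entries are primitive roots.
\end{corollary}

We now describe the method. The approach of \cite{Sho92,Bach97} is to sieve a set of about $X$ elements. Each prime factor of $M$ contributes an error of size $n\sqrt X$, so this requires $X\gg (rn)^2$. Theorem~\ref{theorem 2} essentially reaches that limit. It uses the observation, going back to Erd\H os \cite{Erdos}, that the large prime factors of $p^n-1$ have a small sum of reciprocals. They can then be removed by a union bound, as in the sieve of Cohen and Huczynska \cite{CH}.

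For Theorem~\ref{theorem 1} we ask less of the character sums. We only need to know that no character of large prime order is trivial on our set, and for this $X\asymp n^2$ suffices. A further factor of $n$ is saved by choosing a set that splits into Frobenius orbits of length $n$, because a character that is trivial at one element is trivial at all its conjugates. Frobenius-stable sets were used to shrink factor bases in discrete logarithm computations by Joux and Lercier \cite{JL}. Their construction from elliptic curves is due to Couveignes and Lercier \cite{CL}, and Kleinjung and Wesolowski \cite{KW} and Lido \cite{Lido} showed that every field of small characteristic has a small extension with such a model. We combine these models with Weil's bound and a Fej\'er weight to prove that about $2\sqrt q$ explicit orbits are enough.

We close the introduction with the proof of Corollary~\ref{corollary: prime fields}.

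\begin{proof}[Proof of Corollary~\ref{corollary: prime fields}]
Under GRH the primes up to $2(\log p)^2$ generate $\F_p^*$, by a theorem of Bach \cite{Bach90}. Their number is $k\ll(\log p)^2/\log\log p$. Apply Lemma~\ref{lemma: combine} to them with $B=\lceil(\log p)^4\rceil$. At most
\[
\nu:=\frac{(k-1)\log p}{\log B}\ll\frac{(\log p)^3}{(\log\log p)^2}
\]
of the resulting $B$ elements fail to be primitive. Since $2\nu+1\leq B$ for large $p$, we may output the first $\lfloor 2\nu\rfloor+1$ of them.
\end{proof}

\section{Preparations and lemmas}

We use the Riemann hypothesis for function fields in two forms. For a monic polynomial $g$, let $\Lambda(g)=\deg\varpi$ if $g$ is a power of a monic irreducible polynomial $\varpi$, and let $\Lambda(g)=0$ otherwise. Divisors on a curve over $\F_q$ are always taken to be defined over $\F_q$.

\begin{lemma}\label{lemma: Weil}
Let $q$ be any prime power and let $n\geq 2$.
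\begin{enumerate}[label=(\roman*)]
\item Let $\chi$ be a non-trivial Dirichlet character modulo an irreducible polynomial of degree $n$ over $\F_q$. Then for every $d\geq1$,
\[
\Bigg|\sum_{\substack{g\ \mathrm{monic}\\ \deg g=d}}\Lambda(g)\chi(g)\Bigg|\leq (n-1)q^{d/2}.
\]
\item Let $E$ be an elliptic curve over $\F_q$ and let $\fP$ be a place of $E$ of degree $n$. Let $\psi$ be a character of finite order of the group of divisors prime to $\fP$. Suppose that there is a non-trivial multiplicative character $\chi$ of the residue field of $\fP$ such that $\psi(\dv\varphi)=\chi(\varphi\bmod\fP)$ whenever $\varphi\in\F_q(E)$ is a unit at $\fP$. Then
\[
\Bigg|\sum_{R\in E(\F_q)}\psi\big((R)\big)\Bigg|\leq n\sqrt q.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts follow from Weil's theorem; see \cite[Chapters 4 and 9]{Rosen}. In (i), the $L$-function of $\chi$ is a polynomial of degree at most $n-1$ whose inverse roots have modulus at most $\sqrt q$. The sum is minus the sum of their $d$-th powers. In (ii), $\psi$ is a ray class character of conductor $\fP$. As $E$ has genus one, its $L$-function is a polynomial of degree $\deg\fP=n$ whose inverse roots have modulus $\sqrt q$. The sum is the linear coefficient of this polynomial.
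\end{proof}

In the next two lemmas $q=p^a$ is as in Theorem~\ref{theorem 1}, so that $\sqrt q\geq n+1$. We write $\pi$ for the $q$-power Frobenius map and $O$ for the origin of an elliptic curve. The first lemma is a version of the elliptic model of \cite{CL,KW,Lido} in which the group of rational points is cyclic.

\begin{lemma}\label{lemma: model}
The following can be computed in deterministic polynomial time:
\begin{enumerate}[label=(\roman*)]
\item a field $L=\F_p(\theta)$ with $q^n$ elements, its subfield $\F_q$, and an embedding of $F$ in $L$;
\item an elliptic curve $E$ over $\F_q$ and a point $R_0$ generating $E(\F_q)$, whose order $N$ satisfies $N\leq 2q$ and $N=nm$ for an integer $m>\sqrt q$;
\item a point $P\in E(L)$ with $\pi(P)=P+Q$, where $Q:=mR_0$.
\end{enumerate}
The point $P$ has degree exactly $n$ over $\F_q$.
\end{lemma}

\begin{proof}
An irreducible polynomial of degree $an$ over $\F_p$ can be found in deterministic polynomial time \cite{Sho90}, and this gives $L$. Berlekamp's algorithm \cite{Ber} finds the roots in $L$ of a polynomial deterministically, in time polynomial in $p$, $an$ and the degree. Applying it to $x^q-x$ and to $f$ proves (i).

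Let $t_0$ be the least non-negative residue of $q+1$ modulo $n$. If $p\mid n$ then $t_0\equiv1\pmod p$. If $p\nmid n$ then $p$ does not divide both $t_0$ and $t_0-n$. In either case there is an integer $t$ with
\[
t\equiv q+1\pmod n,\qquad p\nmid t,\qquad |t|\leq n<2\sqrt q.
\]
By a theorem of R\"uck \cite{Ruck} and Voloch \cite{Vol}, for every $t$ prime to $p$ with $|t|\leq2\sqrt q$ there is an elliptic curve over $\F_q$ whose group of rational points is cyclic of order $N=q+1-t$. Since $q$ is polynomially bounded, we find such a curve and a generator by exhaustive search. We have $n\mid N$ and $N\leq q+1+n\leq 2q$. Moreover
\[
N\geq q+1-n\geq n\sqrt q+\sqrt q+1-n>n\sqrt q,
\]
which proves (ii).

The isogeny $\pi-1$ is surjective, so there is a point $P$ over the algebraic closure with $\pi(P)=P+Q$. Then $\pi^j(P)=P+jQ$ for all $j$. As $Q$ has order $n$, the point $P$ has degree $n$ and lies in $E(L)$. To compute it, consider the function
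\[
Z\longmapsto\big(x(Z)-x(Q)\big)^2\big(x(Z)^q-x(Z+Q)\big)
\]
on a Weierstrass model of $E$. It vanishes at $P$, and its only pole is at $O$, of order $2q+4$. Its norm to $\F_q(x)$ is therefore a polynomial of degree $2q+4$ that vanishes at $x(P)$. We find the roots of this polynomial in $L$, find the points of $E(L)$ above them, and test each point.
\end{proof}

Keep the notation of Lemma~\ref{lemma: model}. For $R\in E(\F_q)$ choose $\varphi_R\in\F_q(E)^*$ with
\[
\dv\varphi_R=N(R)-N(O),
\]
and put $u_R:=\varphi_R(P)\in L^*$. The function $\varphi_R$ is unique up to a factor in $\F_q^*$. Miller's algorithm \cite{Miller} evaluates one such function in polynomial time. The lines that it uses meet $E$ only in $\F_q$-rational points, so none of them passes through $P$.

The next lemma is the main step towards Theorem~\ref{theorem 1}. Its proof twists by characters of $E(\F_q)$, as in the work of Kohel and Shparlinski \cite{KS}.

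\begin{lemma}\label{lemma: orbits}
Let $J=\lfloor\sqrt q\rfloor+1$ and
\[
\mathcal R:=\{jR_0:0<|j|<J\}\cup\{-Q\}.
\]
If $\chi$ is a character of $L^*$ of prime order $\ell>2q$, then $\chi(u_R)\neq1$ for some $R\in\mathcal R$.
\end{lemma}

\begin{proof}
The prime $\ell$ divides neither $q-1$ nor $N$. Hence $\chi$ is trivial on $\F_q^*$, and $\chi^N$ is non-trivial.

Let $\fP$ be the place of $P$. Evaluation at $P$ identifies its residue field with $L$. The group of divisor classes of degree zero has order $N$. So for each divisor $D$ prime to $\fP$ there is a function $\varphi_D\in\F_q(E)^*$, unique up to $\F_q^*$, with divisor $N\big(D-(\deg D)(O)\big)$. Define
\[
\psi(D):=\chi\big(\varphi_D(P)\big).
\]
This is a character of finite order. It satisfies $\psi((R))=\chi(u_R)$ for $R\in E(\F_q)$, and $\psi(\dv\varphi)=\chi^N(\varphi(P))$ for every $\varphi$ that is a unit at $\fP$.

Let $\eta$ be a character of $E(\F_q)$. Composing $\eta$ with the map that adds up the points of a divisor, we obtain a character of the divisor group that is trivial on principal divisors. Lemma~\ref{lemma: Weil} (ii) applies to the product of this character with $\psi$, and gives
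\begin{equation}\label{twisted}
\Bigg|\sum_{R\in E(\F_q)}\eta(R)\chi(u_R)\Bigg|\leq n\sqrt q.
\end{equation}

Next we use the Frobenius map. The function $Z\mapsto\varphi_R(Z+Q)$ has divisor $N(R-Q)-N(-Q)$, so it equals $\varphi_{R-Q}/\varphi_{-Q}$ up to a factor in $\F_q^*$. Its value at $P$ is $\varphi_R(\pi(P))=u_R^q$. Therefore
\begin{equation}\label{frobenius}
\chi(u_{R-Q})=\chi(u_R)^q\,\chi(u_{-Q})\qquad\text{for all } R\in E(\F_q).
\end{equation}

Suppose now that $\chi(u_R)=1$ for all $R\in\mathcal R$. We also have $\chi(u_O)=1$, because $\varphi_O$ is constant. Repeated use of \eqref{frobenius} shows that
\begin{equation}\label{trivial on cosets}
\chi(u_R)=1\qquad\text{whenever } R\in jR_0+\langle Q\rangle \text{ and } |j|<J.
\end{equation}
These cosets form the support of the Fej\'er weight
\[
w(R):=\frac1J\,\#\big\{(i,j):0\leq i,j<J,\ R\in(i-j)R_0+\langle Q\rangle\big\}.
\]
Each coset has $n$ points, so $\sum_R w(R)=Jn$. The group $E(\F_q)/\langle Q\rangle$ is generated by $R_0$ and has order $m\geq J$, so $w(O)=1$. With $\eta$ running over the $m$ characters of this group, orthogonality gives
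\[
w(R)=\sum_\eta c_\eta\,\eta(R),\qquad c_\eta:=\frac1{Jm}\Bigg|\sum_{0\leq j<J}\eta(jR_0)\Bigg|^2.
\]
The coefficients $c_\eta$ are non-negative and their sum is $w(O)=1$. From \eqref{trivial on cosets} and \eqref{twisted} we obtain
\[
Jn=\sum_Rw(R)\chi(u_R)\leq\sum_\eta c_\eta\Bigg|\sum_R\eta(R)\chi(u_R)\Bigg|\leq n\sqrt q.
\]
This contradicts $J>\sqrt q$.
\end{proof}

We now show how to turn a generating set into a list. Small primes are handled directly, following Bach \cite{Bach97}. For large primes we use the standard fact that a hyperplane contains few points of the moment curve.

\begin{lemma}\label{lemma: combine}
Let $G$ be the multiplicative group of an explicitly given finite field, let $M=|G|$, and suppose that $g_1,\dots,g_k$ generate $G$. For an integer $B\geq2$ write $M=M_0M_1$, where the prime factors of $M_0$ are at most $B$ and those of $M_1$ exceed $B$. The following can be computed deterministically, in time polynomial in $k$, $B$ and $\log M$:
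\begin{enumerate}[label=(\roman*)]
\item the number $M_0$ and an element $h$ of order $M_0$;
\item elements $\gamma_1,\dots,\gamma_B$ such that the indices $I_j:=[G:\langle\gamma_j\rangle]$ divide $M_1$, and no prime divides more than $k-1$ of them.
\end{enumerate}
In particular $I_1\cdots I_B\leq M^{k-1}$, and $\gamma_j$ is primitive for all but at most $(k-1)\log M/\log B$ values of $j$.
\end{lemma}

\begin{proof}
Trial division gives $M_0$ and its factorization. For each prime power $\ell^v$ exactly dividing $M_0$, there is an $i$ with $g_i^{M/\ell}\neq1$. Then $g_i^{M/\ell^v}$ has order $\ell^v$, and we let $h$ be the product of these elements.

For $1\leq j\leq B$ put
\[
\gamma_j:=h\,\Bigg(\prod_{i=1}^kg_i^{\,j^{i-1}}\Bigg)^{M_0}.
\]
For the analysis, fix a generator $\xi$ of $G$, write $g_i=\xi^{b_i}$, and let $T(y)=\sum_ib_iy^{i-1}\in\Z[y]$. Then $\gamma_j=h\,\xi^{M_0T(j)}$. The two factors have the coprime orders $M_0$ and $M_1/\gcd(M_1,T(j))$, so
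\[
I_j=\gcd\big(M_1,T(j)\big).
\]
Let $\ell$ be a prime factor of $M_1$. Since the $g_i$ generate $G$, the polynomial $T$ is non-zero modulo $\ell$, and it has at most $k-1$ roots there. The integers $1,\dots,B$ are distinct modulo $\ell$, which proves (ii).

It follows that $I_1\cdots I_B$ divides $M_1^{k-1}$. Every $I_j$ other than $1$ exceeds $B$, and this gives the last assertion.
\end{proof}

The remaining two lemmas are needed for Theorem~\ref{theorem 2}. We write $\tau(n)$ for the number of divisors of $n$.

\begin{lemma}\label{lemma: reciprocals}
For $n\geq2$ and $z\geq1$,
\[
\sum_{\substack{\ell\mid p^n-1\\ \ell\geq z,\ \ell\ \mathrm{prime}}}\frac1\ell\ll_p\frac{\tau(n)\log n}{\sqrt z}.
\]
\end{lemma}

\begin{proof}
As in \cite{Erdos}, we group the primes $\ell$ by the order $e$ of $p$ modulo $\ell$, which divides $n$. The primes belonging to a given $e$ divide $p^e-1$, so there are at most $e\log_2p$ of them. If $e\leq\sqrt z$, they contribute at most $(\log_2p)/\sqrt z$. If $e>\sqrt z$, we use that they are congruent to $1$ modulo $e$. They then contribute at most
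\[
\sum_{j\leq e\log_2p}\frac1{je}\ll_p\frac{\log n}{\sqrt z}.
\]
Summing over the divisors $e$ of $n$ gives the result.
\end{proof}

\begin{lemma}\label{lemma: sieve}
There are absolute constants $s\geq1$ and $c>0$ with the following property. Let $z\geq2$, and let $W$ be a product of distinct primes less than $z$. Then there are real numbers $\lambda_e$, for $e\mid W$, such that $\lambda_1=1$, $|\lambda_e|\leq1$, $\lambda_e=0$ for $e>z^s$, and
\[
\sum_{e\mid v}\lambda_e\leq0\quad\text{for all } v\mid W \text{ with } v>1,\qquad\qquad\sum_{e\mid W}\frac{\lambda_e}e\geq\frac c{\log z}.
\]
\end{lemma}

\begin{proof}
Apply the fundamental lemma of sieve theory \cite[Fundamental Lemma 6.3]{IK} with level $z^s$, taking the density to be $1/\ell$ at primes $\ell\mid W$ and $0$ at other primes. The dimension is one, uniformly in $W$. For a large absolute constant $s$ the last sum is at least $\frac12\prod_{\ell\mid W}(1-1/\ell)$, and Mertens' theorem completes the proof.
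\end{proof}

\section{Proofs of Theorems~\ref{theorem 1} and \ref{theorem 2}}

\subsection{Proof of Theorem~\ref{theorem 1}}
Compute the objects of Lemma~\ref{lemma: model}, and let $\Nm:L^*\to F^*$ be the norm. It is surjective and is computed by one exponentiation. Its values are converted to the given representation of $F$ by linear algebra over $\F_p$. Let $g_1,\dots,g_k$ be the elements $\Nm(u_R)$ for $R\in\mathcal R$, so that
\[
k\leq2J-1\leq2\sqrt q+1.
\]

Let $\ell>2q$ be a prime factor of $M$, and let $\chi_1$ be a character of $F^*$ of order $\ell$. Then $\chi_1\circ\Nm$ also has order $\ell$. By Lemma~\ref{lemma: orbits}, some $g_i$ is not an $\ell$-th power.

For the smaller primes we use a second generating set. The element $\theta$ has degree $n$ over $\F_q$. Lemma~\ref{lemma: Weil} (i) with $d=1$ shows that
\[
\Bigg|\sum_{b\in\F_q}\chi(\theta+b)\Bigg|\leq(n-1)\sqrt q<q
\]
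for every non-trivial character $\chi$ of $L^*$. Hence the $q$ elements $\theta+b$ generate $L^*$, and their norms generate $F^*$. Apply Lemma~\ref{lemma: combine} (i) to these norms with $B=2q$. This gives an element $h$ whose order $M_0$ is the part of $M$ composed of primes up to $2q$.

We claim that
\begin{equation}\label{generators}
hg_1^{M_0},\ g_2,\ \dots,\ g_k
\end{equation}
generate $F^*$. Let $\ell$ be a prime factor of $M$. If $\ell\leq2q$, then $g_1^{M_0}$ is an $\ell$-th power and $h$ is not, so their product is not. If $\ell>2q$, then $h$ is an $\ell$-th power and $\ell\nmid M_0$. Thus $hg_1^{M_0}$ is an $\ell$-th power exactly when $g_1$ is. In both cases some element of \eqref{generators} is not an $\ell$-th power. This proves the claim, and with it part (i).

For part (ii), apply Lemma~\ref{lemma: combine} to the generators \eqref{generators} with $B=4q$. The number of $j\leq B$ for which $\gamma_j$ is not primitive is at most
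\[
\frac{(k-1)\log M}{\log B}<\frac{2\sqrt q\cdot n\log p}{\log q}=\frac{2n\sqrt q}a.
\]
Let $H=\lceil4n\sqrt q/a\rceil$. Since $n\leq\sqrt q-1$ we have $H\leq B$. More than half of $\gamma_1,\dots,\gamma_H$ are therefore primitive. Every step takes time $(qn)^{O(1)}=(pn)^{O(1)}$.

\subsection{Proof of Theorem~\ref{theorem 2}}
Implied constants may depend on $p$. Let $1\leq d<n$ and $X=p^d$. The monic polynomials $g$ of degree $d$ are prime to $f$, and their weights $\Lambda(g)$ add up to $X$. For $e\mid M$, let $A_e$ be the total weight of those that are $e$-th powers modulo $f$. By orthogonality and Lemma~\ref{lemma: Weil} (i),
\begin{equation}\label{remainder}
\left|A_e-\frac Xe\right|=\Bigg|\frac1e\sum_{\substack{\chi^e=1\\ \chi\neq1}}\ \sum_{\substack{g\ \mathrm{monic}\\ \deg g=d}}\Lambda(g)\chi(g)\Bigg|\leq n\sqrt X.
\end{equation}

Put $z=\tau(n)^2(\log n)^6$. The divisor bound gives
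\begin{equation}\label{size of z}
\log z\ll\frac{\log n}{\log\log n}.
\end{equation}
Let $W$ be the product of the prime factors of $M$ that are less than $z$. For each $g$, let $v(g)$ be the product of the primes $\ell\mid W$ such that $g$ is an $\ell$-th power modulo $f$. A divisor $e$ of $W$ divides $v(g)$ exactly when $g$ is an $e$-th power. Lemma~\ref{lemma: sieve} and \eqref{remainder} therefore give
\[
\sum_{v(g)=1}\Lambda(g)\geq\sum_g\Lambda(g)\sum_{e\mid v(g)}\lambda_e=\sum_{e\mid W}\lambda_eA_e\geq\frac{cX}{\log z}-z^sn\sqrt X.
\]

It remains to discard the $\ell$-th powers for the primes $\ell\mid M$ with $\ell\geq z$. By \eqref{remainder} and Lemma~\ref{lemma: reciprocals}, their total weight is at most
\[
\sum_{\substack{\ell\mid M\\ \ell\geq z}}A_\ell\leq O\left(\frac X{(\log n)^2}\right)+rn\sqrt X.
\]
In view of \eqref{size of z}, for large $n$ the primitive $g$ have total weight at least
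\[
\frac{cX}{2\log z}-(r+z^s)\,n\sqrt X.
\]
This is positive when $X>Y^2$, where
\[
Y:=\frac2c\,n(r+z^s)\log z.
\]

By \eqref{size of z} we have $z^s=n^{o(1)}$, so $Y\ll_\varepsilon rn^{1+\varepsilon/2}$. Using also $r\ll n/\log n$, we find that $Y\ll n^2/\log\log n$. Choose the least $d$ with $p^d>Y^2$. Then $p^d\leq pY^2$, and $d<n$ when $n$ is large. So some primitive polynomial of degree $d$ is a power of a monic irreducible polynomial. That irreducible polynomial is itself primitive and has degree at most $d$, which proves the theorem.

\section{Further remarks}

Theorem~\ref{theorem 2} and its proof remain valid over any fixed finite field in place of $\F_p$. In Theorem~\ref{theorem 1} (ii), taking $B=4q^A$ for a fixed integer $A\geq1$ shortens the list to $\lceil4n\sqrt q/(Aa)\rceil$ entries, and the running time is still polynomial. Lemma~\ref{lemma: reciprocals} has no counterpart for the prime factors of $p-1$, so our argument does not improve the exponent in Shoup's conditional bound $O((\log p)^6)$ for the least primitive root modulo $p$ \cite{Sho92}.

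We do not solve the problem of computing a single primitive element, since the algorithm cannot tell which entries of its list are primitive. Nor can the passage from generators to a list be made more economical without using further information about the generators. Suppose that a fixed list of exponent vectors in $\Z^k$ is to produce a primitive element from every generating $k$-tuple of a cyclic group whose order has $r$ prime factors. Then the list must have more than $r(k-1)$ entries. Otherwise we could split it into $r$ blocks of at most $k-1$ vectors, one block for each prime $\ell$, and choose a non-zero vector modulo $\ell$ orthogonal to that block. The Chinese remainder theorem would then give a generating tuple for which every entry fails.

\end{document}
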